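# Exponential mixing for the penalised nematic liquid crystals and the Navier–Stokes equations driven by a single Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long time behaviour of the penalised Ericksen–Leslie system in a bounded planar domain with a no-slip wall. Firstly, suppose that the domain is star-shaped and that the director is uniformly anchored at the wall. We prove that one real Brownian motion, entering only through the term $(n\times h)\circ dW$, makes the coupled system exponentially mixing for a generic smooth field $h$. Secondly, we prove the same for the Navier–Stokes equations in any smooth bounded domain, forced by $g\,dW$, where $W$ is one real Brownian motion and $g$ is a generic smooth field supported in an arbitrarily small disc. In both cases the same profile works for every viscosity and every noise intensity, and all finite dimensional projections of the invariant measure have densities. The proofs replace Hörmander's bracket condition by a regularity argument: solutions of the adjoint linearised equation are slightly smoother than the profile of the noise, and for a generic profile no nonzero covector with this extra smoothness annihilates all the brackets.

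## 1. Introduction

A nematic liquid crystal is a fluid of rod-like molecules with a locally preferred orientation. In the theory of Ericksen and Leslie its state consists of a velocity $v$ and a director field $n$. Lin and Liu [19] simplified this theory and replaced the constraint $|n|=1$ by the penalty $f(n)=\varepsilon^{-2}(|n|^2-1)n$. Brzeźniak, Hausenblas and Razafimandimby [2] added a random body force and a fluctuating magnetic field. When the body force is additive and of rank one, their system in a bounded smooth domain $\mathcal O\subset\mathbb R^2$ reads

$$
\begin{aligned}
dv+\big[v\cdot\nabla v-\mu\Delta v+\nabla p+\lambda\operatorname{div}(\nabla n\odot\nabla n)\big]dt&=\sigma g\,dW_1,\qquad \operatorname{div}v=0,\\
dn+\big[v\cdot\nabla n-\gamma(\Delta n-f(n))\big]dt&=\sigma\,(n\times h)\circ dW_2 .
\end{aligned}\tag{1.1}
$$

Here $n$ takes values in $\mathbb R^3$, $(\nabla n\odot\nabla n)_{ij}=\partial_in\cdot\partial_jn$, and $W_1,W_2$ are independent real Brownian motions. The *parameters* $\mu,\lambda,\gamma,\varepsilon,\sigma$ are positive numbers, and the *profiles* $g,h$ are smooth vector fields. We fix a unit vector $e$ and impose

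$$
v=0,\qquad n=e\qquad\text{on }\partial\mathcal O. \tag{1.2}
$$

The paper [2] uses the Neumann condition for $n$. Under that condition the isotropic state $n\equiv0$ is invariant and carries an invariant measure of its own. This is why we anchor the director, as in [19].

If $h=0$ and $n\equiv e$, then (1.1) reduces to the Navier–Stokes equations

$$
dv+[v\cdot\nabla v-\mu\Delta v+\nabla p]\,dt=\sigma g\,dW_1,\qquad \operatorname{div}v=0,\qquad v|_{\partial\mathcal O}=0. \tag{1.3}
$$

The system (1.1) was proposed in order to understand how a fluctuating field affects a nematic when the flow it induces is taken into account. Global well-posedness in two dimensions is proved in [2], and later works such as [4, 5, 9] deal with existence and regularity. We ask whether the material reaches a statistical equilibrium which does not depend on its initial state. The difficulty is that the noise has only one or two directions, while the number of unstable directions may grow without bound with the parameters. Our results are the following.

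(i) Let $\mathcal O$ be star-shaped and fix $g$, possibly $g=0$. For a generic smooth $h$ and all values of the parameters, (1.1)–(1.2) has a unique invariant measure. It attracts the law of every solution exponentially fast, and its finite dimensional projections have densities (Theorem 3.2).

(ii) Let $\mathcal O$ be arbitrary and let $K\subset\mathcal O$ be any closed disc. For a generic smooth $g$ supported in $K$, the same conclusions hold for (1.3) for all $\mu$ and $\sigma$ (Theorem 4.1).

(iii) Both results are deduced from an abstract criterion (Theorem 5.2). It needs no quantitative bound on the Malliavin matrix, and only small moments of the Lipschitz constant of the flow.

Unique ergodicity of the two dimensional Navier–Stokes equations was first proved with noise in all modes by Flandoli and Maslowski [10]. It was then proved with noise in a finite number of modes which grows with the Reynolds number; see [6], the book [18] and the references therein. Hairer and Mattingly [15] treated noise whose rank does not depend on the viscosity. Their argument uses the explicit interaction of Fourier modes on the torus, and so does the work of Földes, Glatt-Holtz, Richards and Thomann [11] on the Boussinesq system. Shirikyan [23] treated localised noise in bounded domains, but that noise is bounded and has sufficiently many active modes. Bounded degenerate noise is studied by Kuksin, Nersesyan and Shirikyan [17]. For multiplicative noise, Gerasimovičs and Hairer [14] obtained densities of projections under a bracket condition. We know of no earlier ergodic theorem for (1.1) with one Brownian motion, nor of one for the no-slip problem (1.3) with white noise of rank independent of the viscosity.

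As in the work of Mattingly and Pardoux [21], a covector orthogonal to the range of the Malliavin derivative generates an adjoint solution which annihilates a family of Lie brackets. The usual next step is to show that these brackets span a dense set. We do not prove this. We use instead that the adjoint solution has at least half a derivative more than the profile, at every level of regularity. A generic profile contains wave packets of arbitrarily high frequency, and the adjoint solution is too smooth to cancel their contribution to the brackets.

The idea that fast oscillations produce a slowly varying stress is familiar from control theory [1] and convex integration [3]. Our abstract criterion combines the transformation of the noise used in [17, 23] with the weak Harris theorem of [16]. "Generic" always means outside a set of first Baire category. We do not decide whether a given explicit profile has the required property.

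The article is organised as follows. Section 2 contains the notation and the preparatory lemmata. Sections 3 and 4 deal with (1.1) and (1.3), respectively. The abstract criterion is proved in Section 5, and the estimates for the solutions are proved in the appendices.

## 2. Functional spaces and preparatory lemmata

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence free fields on $\mathcal O$. We denote by $\Pi$ the Helmholtz–Leray projection, by $A$ the Stokes operator, and by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and pairing of $L^2$. The state of the system is $y=(v,n-e)$, and we put

$$
\mathbf H=H\times H_0^1,\qquad |y|^2=\|v\|^2+\lambda\|\nabla n\|^2,\qquad X=\{y\in\mathbf H:\ |n|\le1\text{ a.e.}\}.
$$

For (1.3) we take $\mathbf H=X=H$ and omit the second components everywhere. The profiles belong to the Fréchet spaces

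$$
\mathcal H=\{h\in C^\infty(\mathbb R^2;\mathbb R^3):h=0\text{ outside }\mathcal O\},\qquad
\mathcal G_K=\{g\in C^\infty(\mathbb R^2;\mathbb R^2):\operatorname{div}g=0,\ \operatorname{supp}g\subset K\},
$$

where $K\subset\mathcal O$ is compact. Let $\Omega$ be the space of continuous paths $W:[0,1]\to\mathbb R^2$ starting from $0$. We equip it with the supremum norm and the Wiener measure $\mathbb P$, and we put $\mathcal C=C_c^\infty((0,1);\mathbb R^2)$.

We remove the stochastic integrals by the Doss–Sussmann transformation. Let $R_w(x)\in SO(3)$, $w\in\mathbb R$, be the group generated by $a\mapsto a\times h(x)$. For $w\in\mathbb R^2$ set

$$
v=u+\sigma w_1g,\qquad n=R_{\sigma w_2}m, \tag{2.1}
$$

$$
F(u,m;w)=\Big(-\mu Av-\Pi\operatorname{div}(v\otimes v+\lambda\nabla n\odot\nabla n),\ \ R_{\sigma w_2}^{-1}(\gamma\Delta n-v\cdot\nabla n)-\gamma f(m)\Big).
$$

With $w=W(t)$ in (2.1), Itô's formula shows that (1.1) is equivalent to

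$$
\partial_t(u,m)=F(u,m;W(t)). \tag{2.2}
$$

This equation makes sense for every $W\in\Omega$. We use the spaces

$$
\begin{aligned}
\mathcal Z&=L^2(V\times (H^2\cap H^1_0))\cap H^1(V^*\times L^2),\\
\mathcal Z_1&=L^2(D(A)\times H^3)\cap H^1(H\times H^1_0),\\
\mathcal Z_*&=L^2(D(A)\times H_0^1)\cap H^1(H\times H^{-1}),
\end{aligned}
$$

whose norms are understood to include the supremum in time of the trace norm.

**Proposition 2.1.** *Let $y_0\in X$ and $W\in\Omega$.*

1. *Equation (2.2) has a unique solution with $(u,m-e)\in\mathcal Z$. It satisfies $|m|\le1$ and belongs to $\mathcal Z_1$ on $[t_0,1]$ for every $t_0>0$.*
2. *The map $\Phi(y_0,W)=y(1)$ extends to a $C^1$ map on a neighbourhood of $X\times\Omega$, and $D_y\Phi$ is a compact operator. If $B\subset X$ is bounded and $\mathcal K\subset\Omega$ is compact, then $\Phi(B\times\mathcal K)$ is relatively compact.*
3. *For $z_1\in H\times H^{-1}$, the adjoint of the linearisation of (2.2) has a weakly continuous solution $z=(\xi,\tilde\eta)$ with $z(1)=z_1$. It belongs to $\mathcal Z_*$ on $[0,t_1]$ for every $t_1<1$.*

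*All these norms are bounded in terms of $t_0$, $t_1$, $|y_0|$, $\|z_1\|$, $\|W\|_\infty$ and the $C^3$ norms of the profiles, locally uniformly in the parameters.*

The proof is given in Appendix A. We write $\eta=R_{\sigma W_2}\tilde\eta$ and $D=\frac12(\nabla\xi+\nabla\xi^T)$. The adjoint equations are then

$$
\begin{aligned}
\partial_t\xi+\mu\Delta\xi+2Dv-(\nabla n)^T\eta&=\nabla\pi,\\
R_{\sigma W_2}\partial_t\tilde\eta+\gamma\Delta\eta+v\cdot\nabla\eta-\gamma f'(n)\eta-2\lambda\,\partial_i(D_{ij}\partial_jn)&=0,
\end{aligned}\tag{2.3}
$$

with summation over repeated indices.

Suppose that $D_W\Phi(y_0,W)\,\mathcal C$ is not dense in $\mathbf H$. The map (2.1) is an affine isomorphism of $\mathbf H$, and the elements of $\mathcal C$ vanish at $t=1$. Hence Duhamel's formula gives some $z_1\neq0$ such that $\int_0^1\langle z,\partial_wF\rangle\cdot c\,dt=0$ for all $c\in\mathcal C$. This means that

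$$
\big\langle z(t),\partial_wF(u(t),m(t);W(t))\big\rangle=0,\qquad 0<t<1. \tag{2.4}
$$

Our main task is to show that (2.4) forces $z=0$.

Let $\Omega_0$ be the set of $\frac25$-Hölder paths such that, for almost every $t$, every point of $\mathbb R^2$ is a limit point of $r^{-1/2}(W(t+r)-W(t))$ as $r\downarrow0$. Blumenthal's law and Fubini's theorem give $\mathbb P(\Omega_0)=1$. The next lemma is an elementary form of "true roughness" [12].

**Lemma 2.2.** *Let $W\in\Omega_0$ and let $\Theta:(0,1)\times\mathbb R^2\to\mathbb R$ have a jointly continuous derivative $\partial_w\Theta$. Assume that $\Theta(t,W(t))=0$ for all $t$, and that $\Theta(t+r,W(t))=o(r^{1/2})$ as $r\downarrow 0$ for almost every $t$. Then $\partial_w\Theta(t,W(t))=0$ for all $t$.*

*Proof.* For almost every $t$ and any $a\in\mathbb R^2$ there is a sequence $r\downarrow0$ along which $W(t+r)-W(t)=r^{1/2}(a+o(1))$. Along this sequence

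$$0=\Theta(t+r,W(t+r))=r^{1/2}\big(\partial_w\Theta(t,W(t))\cdot a+o(1)\big).$$

The assertion follows by continuity. ∎

We now state the gain of regularity on which the paper rests. Put $\mathcal O_l=\{x\in\mathcal O:\operatorname{dist}(x,\partial\mathcal O)>1/l\}$.

**Proposition 2.3.** *Let $s\ge4$ and $j,l\geq1$ be integers. Assume that the parameters lie in $[1/j,j]$, that $|y_0|$, $\|z_1\|$ and $\|W\|_{C^{2/5}}$ are at most $j$, and that $1/j\le t\le1-1/j$. Then the norm of $(v,n,\eta,\xi,\nabla\xi)(t)$ in $C^{s+1/2}(\mathcal O_l)$ is bounded in terms of $s$, $j$, $l$ and an upper bound for $\|g\|_{C^s}+\|h\|_{C^s}$.*

The proof is given in Appendix B.

From now on $p\in\mathcal F$ denotes the profile to be chosen. In Section 3, $g$ is fixed, $p=h$ and $\mathcal F=\mathcal H$. In Section 4, $h=0$, $p=g$ and $\mathcal F=\mathcal G_K$. Proposition 2.3 provides functions $\Gamma_j(s,l,M)$, continuous and increasing in $M$, such that every component $\varphi$ of $(v,n,\eta,\xi,\nabla\xi)(t)$ satisfies

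$$
\|\varphi\|_{C^{s+1/2}(\mathcal O_l)}\le\Gamma_j(s,l,\|p\|_{C^s})\qquad\text{for all }s\ge4,\ l\ge1. \tag{2.5}
$$

We enlarge the $\Gamma_j$ inductively so that two further properties hold. The constants of modulus at most $j$ satisfy (2.5) with index $j$. The sum and the product of two functions satisfying (2.5) with index $j$ satisfy it with index $j+1$.

**Definition 2.4.** A function $\varphi\in C^\infty(\mathcal O)$ is *$p$-tame* if (2.5) holds for some $j$.

The $p$-tame functions form an algebra. If $W\in\Omega_0$ and $0<t<1$, this algebra contains the components of $(v,n,\eta,\xi,\nabla\xi)(t)$, whatever the parameters and the data.

**Lemma 2.5.** *Let $\mathcal R\subset\mathcal F\times C^\infty(\mathcal O)^d$ be closed, and let $\ell$ be a continuous function on $\mathcal F\times C^\infty(\mathcal O)^d$. Assume that for every $p\in\mathcal F$ and $s\ge4$ there is a sequence $p_N\in\mathcal F$ such that*

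- *$p_N$ is bounded in $C^s$ and converges to $p$ in $C^{s-1}$;*
- *$\ell(p_N,\varphi_N)\to0$ whenever $(p_N,\varphi_N)\in\mathcal R$ and $\varphi_N$ is bounded in $C^{s+1/2}_{\rm loc}(\mathcal O)$.*

*Then, for generic $p$, we have $\ell(p,\varphi)=0$ for all $p$-tame $\varphi$ with $(p,\varphi)\in\mathcal R$.*

*Proof.* Let $E_j$ be the set of all $p$ for which some $\varphi$ satisfies (2.5), $(p,\varphi)\in\mathcal R$ and $|\ell(p,\varphi)|\ge1/j$. This set is closed by the Arzelà–Ascoli theorem. Suppose that it has an interior point $p$. Then, for some $s$, it contains all elements of $\mathcal F$ which are close to $p$ in $C^{s-1}$. In particular it contains $p_N$ for large $N$. The corresponding $\varphi_N$ are bounded in $C^{s+1/2}_{\rm loc}$ by (2.5), and this contradicts $|\ell(p_N,\varphi_N)|\ge1/j$. Thus every $E_j$ is nowhere dense. ∎

## 3. Exponential mixing for the nematic liquid crystals

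We say that an equation is *exponentially mixing* if it has a unique invariant probability measure $\mathfrak m$ on $X$, and there are $C,c,\kappa>0$ such that

$$
\Big|\mathbb E\,\psi(y(t))-\int_X\psi\,d\mathfrak m\Big|\le C\big(\|\psi\|_\infty+\operatorname{Lip}\psi\big)\,e^{\kappa|y_0|^2-ct} \tag{3.1}
$$

for all $y_0\in X$, all $t\ge0$ and all bounded Lipschitz functions $\psi$.

**Assumption 3.1.** The only solution of $\Delta n=f(n)$ in $\mathcal O$ with $|n|\le1$ and $n=e$ on $\partial\mathcal O$ is $n\equiv e$.

This holds for every $\varepsilon$ when $\mathcal O$ is star-shaped, say about the origin. Indeed, if $\nu$ is the outer normal, Pohozaev's identity reads

$$\varepsilon^{-2}\int_{\mathcal O}(1-|n|^2)^2\,dx=-\int_{\partial\mathcal O}(x\cdot\nu)|\partial_\nu n|^2\le0 .$$

Hence $f(n)=0$, so $n$ is harmonic and $n\equiv e$.

**Theorem 3.2.** *Let Assumption 3.1 hold, and fix a divergence free $g\in C_c^\infty(\mathcal O;\mathbb R^2)$, possibly $g=0$. For generic $h\in\mathcal H$ and all $\mu,\lambda,\gamma,\varepsilon,\sigma>0$, the system (1.1)–(1.2) is exponentially mixing. Moreover, the image of $\mathfrak m$ under any bounded linear surjection $\mathbf H\to\mathbb R^d$ is absolutely continuous.*

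*Proof.* We apply Theorem 5.2. Its hypothesis (A1) follows from Proposition 2.1, and (A3) and (A4) are proved in Appendix C. Hypothesis (A2), the density of the range of $D_W\Phi$, is the subject of Subsections 3.1–3.3.

This gives (3.1) at integer times. The Markov property and (C.2) extend it to all times. The limit $\mathfrak m$ is invariant by the Feller property, and it is unique by (3.1). ∎

### 3.1. An identity on the level sets of $|h|$

Let $W\in\Omega_0$ and assume (2.4). The terms $Au$ and $\Delta m$ in $F$ do not depend on $w$. By Proposition 2.1(1), for every multi-index $\alpha\neq0$ and fixed $w$, the function $\partial_w^\alpha F(u,m;w)$ therefore belongs to

$$L^2(H\times H_0^1)\cap H^1(V^*\times L^2)$$

on compact subintervals of $(0,1)$. Since $z\in\mathcal Z_*$, the pairing $\langle z,\partial_w^\alpha F\rangle$ is absolutely continuous in $t$. Its derivative is dominated by a locally integrable function, uniformly for bounded $w$.

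We can thus apply Lemma 2.2 repeatedly. It shows that all derivatives of $w\mapsto\langle z(t),F(u(t),m(t);w)\rangle$ vanish at $w=W(t)$. This function is entire, so it is constant. Varying only $w_2$, we find that for each fixed $t\in(0,1)$ the function

$$
I(w)=\big\langle\eta,R_w^{-1}(\gamma\Delta-v\cdot\nabla)(R_wn)\big\rangle+\lambda\big\langle D,\nabla(R_wn)\odot\nabla(R_wn)\big\rangle
$$

does not depend on $w\in\mathbb R$.

Define vectors $\mathsf A_i$ by $R_w^{-1}(\partial_iR_w)a=a\times\mathsf A_i$, so that $\mathsf A_i=\int_0^wR_{-r}\partial_ih\,dr$. After one integration by parts we obtain

$$
0=I(w)-I(0)=\int_{\mathcal O}\big[\mathsf A_i\cdot b_i+Q_{ij}(\mathsf A_i,\mathsf A_j)\big]dx. \tag{3.2}
$$

Here $b_i$ and $Q_{ij}$ are given, for $a,a'\in\mathbb R^3$, by

$$
\begin{aligned}
a\cdot b_i&=\gamma\eta\cdot(\partial_in\times a)+\big(2\lambda D_{ij}\partial_jn-\gamma\partial_i\eta-v_i\eta\big)\cdot(n\times a),\\
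Q_{ij}(a,a')&=\gamma\delta_{ij}\Big[\tfrac12(a\cdot n)(a'\cdot\eta)+\tfrac12(a'\cdot n)(a\cdot\eta)-(a\cdot a')(n\cdot\eta)\Big]+\lambda D_{ij}(n\times a)\cdot(n\times a').
\end{aligned}
$$

We extend $Q_{ij}$ bilinearly to complex vectors. Put $\varphi=(v/\gamma,n,\gamma\eta,\lambda D)$, which is $h$-tame. The coefficients of $Q$ are polynomials in $\varphi$, and those of $b$ are polynomials in $(\varphi,\nabla\varphi)$. These polynomials do not involve the parameters.

On $\{h\ne0\}$ write $h=\rho\,\omega$ with $\rho=|h|$. Since $R_{-r}$ is the rotation about $\omega$ through the angle $r\rho$,

$$
\mathsf A_j=w\,\partial_j\rho\;\omega+\omega\times\partial_j\omega+e^{\mathrm iw\rho}c_j+e^{-\mathrm iw\rho}\bar c_j,\qquad c_j=-\tfrac12(\mathrm i\,\partial_j\omega+\omega\times\partial_j\omega).
$$

The integrand in (3.2) is therefore a sum of polynomials in $w$ multiplied by $e^{\mathrm ikw\rho}$, $|k|\le2$. The terms with $k>0$ are $e^{\mathrm iw\rho}(wP_1+P_0)+e^{2\mathrm iw\rho}P_2$, where

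$$
P_1=2Q_{ij}(\partial_i\rho\;\omega,c_j),\qquad P_0=c_i\cdot b_i+2Q_{ij}(\omega\times\partial_i\omega,c_j),\qquad P_2=Q_{ij}(c_i,c_j).
$$

On $\{h=0\}$ the integrand is a polynomial in $w$.

Let $\chi\in C_c^\infty(0,\infty)$. We integrate (3.2) against the Schwartz function $\check\chi$ determined by $\int\check\chi(w)e^{\mathrm iwr}dw=\chi(r)$. Fubini's theorem applies, because $|\mathsf A_i|\le C|w|$ and $b,Q$ are integrable. The terms with $k\le0$ disappear, and we obtain

$$
\int_{\mathcal O}\big[-\mathrm i\chi'(\rho)P_1+\chi(\rho)P_0+\chi(2\rho)P_2\big]dx=0\qquad\text{for all }\chi\in C_c^\infty(0,\infty). \tag{3.3}
$$

Each of these integrands has compact support in $\mathcal O$, locally uniformly in $h$. Hence the pairs $(h,\varphi)$ satisfying (3.3) form a closed set, as required in Lemma 2.5.

### 3.2. Two properties of a generic field

For a vector $\beta$ set $q(\beta)=\partial_i\rho\,\partial_j\rho\,Q_{ij}(\omega,\beta)$.

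**Lemma 3.3.** *For generic $h$, every $h$-tame $\varphi$ which satisfies (3.3) also satisfies $q(\beta)=0$ at every point of $\{h\neq0\}$ and for every $\beta\perp h$.*

*Proof.* Fix $a\in C_c^\infty(\mathcal O;\mathbb R^3)$ and put

$$\beta=e^{-1/\rho}\,a\times\omega,\qquad \ell(h,\varphi)=\int_{\{h\ne0\}}q(\beta)\,dx .$$

The factor $e^{-1/\rho}$ makes $\ell$ continuous for the $C^1$ topology in $h$ and the locally uniform topology in $\varphi$. It suffices to check the hypothesis of Lemma 2.5 for this $\ell$, and then to let $a$ run through a countable dense set.

Given $h$ and $s$, let $\delta=N^{-s}$ and

$$
h_N=\exp\big(\delta\,e^{-1/\rho}\cos(N\rho)\,a\times\big)\,h .
$$

This sequence lies in $\mathcal H$, is bounded in $C^s$, and converges to $h$ in $C^{s-1}$. We have $|h_N|=\rho$. On compact subsets of $\{h\neq0\}$,

$$
\omega_N=\omega+O(\delta),\qquad \partial_j\omega_N=\partial_j\omega-\delta N\sin(N\rho)\,\partial_j\rho\;\beta+O(\delta). \tag{3.4}
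$$

Let $(h_N,\varphi_N)$ satisfy (3.3), with $\varphi_N$ bounded in $C^{s+1/2}_{\rm loc}$. Passing to a subsequence, we may assume that $\varphi_N\to\varphi$ in $C^1_{\rm loc}$. We have to prove that $\ell(h,\varphi)=0$.

By Sard's theorem, the positive critical values of $\rho$ form a relatively closed null set $Z\subset(0,\infty)$. Take a real function $\chi_0\in C_c^\infty((0,\infty)\setminus(Z\cup2Z))$, and use $\chi(r)=\chi_0(r)e^{\mathrm iNr}$ in (3.3).

First we evaluate the left side of (3.3) at $(h,\varphi_N)$. The gradient of $\rho$ does not vanish on the support of the integrand. Near this support $P_1$ and $P_2$ are bounded in $C^s$, and $P_0$ is bounded in $C^{s-1}$. Repeated integration by parts shows that the integral is $O(N^{1-s})=O(\delta N)$.

Next we replace $h$ by $h_N$. By (3.4), $P_0$ and $P_2$ change by $O(\delta N)$, while $P_1$ changes by

$$\delta N\sin(N\rho)\,q_N(\mathrm i\beta+\omega\times\beta)+O(\delta).$$

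Here $q_N$ is formed from $(h,\varphi_N)$. Since $-\mathrm i\chi'=N\chi+O(1)$, identity (3.3) for $(h_N,\varphi_N)$ gives

$$
\delta N^2\int\chi_0(\rho)\,e^{\mathrm iN\rho}\sin(N\rho)\,q_N(\mathrm i\beta+\omega\times\beta)\,dx=O(\delta N).
$$

On the support of $\chi_0(\rho)$, the functions $e^{\mathrm iN\rho}\sin(N\rho)$ converge weakly to $\mathrm i/2$. We divide by $\delta N^2$, pass to the limit and take real parts. This gives $\int\chi_0(\rho)q(\beta)\,dx=0$.

Finally, let $\chi_0$ increase to $1$ on $(0,\infty)\setminus(Z\cup2Z)$. Almost everywhere on $\rho^{-1}(Z\cup2Z)$ we have $\nabla\rho=0$, and hence $q=0$. Therefore $\ell(h,\varphi)=0$. ∎

The next lemma says that the components of a generic $h$ and of its gradient are algebraically independent over the tame functions.

**Lemma 3.4.** *For generic $h$ the following holds. Let $P(x;\zeta,Z_1,Z_2)$ be a polynomial in $\zeta,Z_1,Z_2\in\mathbb R^3$ whose coefficients are $h$-tame functions of $x$. If $P(x;h,\partial_1h,\partial_2h)=0$ in $\mathcal O$, then all the coefficients vanish.*

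*Proof.* Fix the degree, an index $i\in\{1,2\}$ and $a\in C_c^\infty(\mathcal O;\mathbb R^3)$. We apply Lemma 2.5 with $\varphi$ equal to the list of coefficients, with the relation $P(h,\nabla h)=0$, and with

$$\ell=\int a\cdot\partial_{Z_i}P(h,\nabla h)\,dx,\qquad h_N=h+\delta a\cos(Nx_i),\qquad \delta=N^{-s}.$$

Suppose that $P_N(h_N,\nabla h_N)=0$ and that the coefficients of $P_N$ are bounded in $C_{\rm loc}^{s+1/2}$. Then

$$
0=P_N(h,\nabla h)-\delta N\sin(Nx_i)\,a\cdot\partial_{Z_i}P_N(h,\nabla h)+O(\delta).
$$

Integrate against $\vartheta\sin(Nx_i)$, where $\vartheta\in C_c^\infty(\mathcal O)$ equals $1$ on the support of $a$. The first term contributes $O(N^{-s-1/2})$. After division by $\delta N$ we obtain $\ell(h_N,\varphi_N)\to0$.

For polynomials which do not depend on $Z_1,Z_2$ we take instead $\ell=\int a\cdot\partial_\zeta P(h)\,dx$. Now

$$0=P_N(h)+\delta\cos(Nx_i)\,a\cdot\partial_\zeta P_N(h)+O(\delta^2).$$

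Integrate against $\vartheta\cos(Nx_i)$. The first term is again $O(N^{-s-1/2})=o(\delta)$, so $\ell(h_N,\varphi_N)\to0$.

Taking a countable intersection, we obtain two implications for generic $h$. If a polynomial with tame coefficients vanishes at $(h,\nabla h)$, then so do its derivatives in $Z_1,Z_2$. If in addition it does not depend on $Z_1,Z_2$, then so do its derivatives in $\zeta$.

By iterating the first implication, the coefficient in $P$ of each monomial in $Z_1,Z_2$ vanishes at $\zeta=h$. By iterating the second, each such coefficient is the zero polynomial in $\zeta$. ∎

### 3.3. Density of the range

Let $h$ have the properties stated in Lemmata 3.3 and 3.4. Let $W\in\Omega_0$ and assume (2.4). For $\beta\perp\omega$ we have

$$2q(\beta)=\gamma|\nabla\rho|^2\big[(\omega\cdot n)(\beta\cdot\eta)+(\omega\cdot\eta)(\beta\cdot n)\big]-2\lambda D(\nabla\rho,\nabla\rho)(\omega\cdot n)(\beta\cdot n).$$

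By Lemma 3.3, at every time $t\in(0,1)$ the identity

$$
\gamma|\theta|^2\big[(\zeta\cdot n)\,\zeta\times\eta+(\zeta\cdot\eta)\,\zeta\times n\big]=2\lambda D(\theta,\theta)\,(\zeta\cdot n)\,\zeta\times n,\qquad \theta=(\zeta\cdot Z_1,\zeta\cdot Z_2), \tag{3.5}
$$

holds in $\mathcal O$ for $\zeta=h$ and $Z_i=\partial_ih$. Its coefficients are tame. By Lemma 3.4 it holds for all $\zeta,Z_1,Z_2$, and hence for all $\zeta\in\mathbb R^3$ and $\theta\in\mathbb R^2$.

Consider a point at which $n\ne0$, and choose $\zeta$ with $(\zeta\cdot n)\,\zeta\times n\neq0$. Then (3.5) shows that $D(\theta,\theta)/|\theta|^2$ does not depend on $\theta$. Since $D$ is symmetric and trace free, $D=0$. Now (3.5) says that every nonzero $\zeta$ is an eigenvector of $n\otimes\eta+\eta\otimes n$. This matrix has rank at most two, so it vanishes. Thus $\eta=0$ at the point considered.

It remains to show that such points are dense in $(0,1)\times\mathcal O$. Locally in this set we have

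$$|\partial_tm-\gamma\Delta m|\le C(|m|+|\nabla m|).$$

By the unique continuation theorem of Saut and Scheurer [22], a solution of this inequality which vanishes on $J\times U$, with $J$ an open interval and $U$ open and nonempty, vanishes on $J\times\mathcal O$. The boundary condition $m=e$ excludes this.

By continuity, $D=0$ and $\eta=0$ in $(0,1)\times\mathcal O$. Since $\|\nabla\xi\|^2=2\|D\|^2$ for $\xi\in V$, we get $z(t)=0$ for $0<t<1$, and hence $z_1=0$. Therefore $D_W\Phi(y_0,W)\,\mathcal C$ is dense for all $y_0\in X$, all $W\in\Omega_0$ and all values of the parameters. This proves (A2).

## 4. Exponential mixing for the Navier–Stokes equations

In this section $\mathcal O$ is any bounded smooth domain and $K\subset\mathcal O$ is a closed disc.

**Theorem 4.1.** *For generic $g\in\mathcal G_K$ and all $\mu,\sigma>0$, equation (1.3) is exponentially mixing. Moreover, the image of its invariant measure under any bounded linear surjection $H\to\mathbb R^d$ is absolutely continuous.*

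*Proof.* As in Theorem 3.2, only (A2) has to be checked. This is done in Subsections 4.1–4.3. ∎

**Corollary 4.2.** *Let Assumption 3.1 hold, let $h=0$, and let $g$ be as in Theorem 4.1. Then (1.1)–(1.2) has exactly one invariant measure. Under this measure $n\equiv e$, and the law of $v$ is the invariant measure of (1.3).*

*Proof.* The set $S=\{y\in X:n\cdot e\ge0\}$ is invariant by the maximum principle. It is reached with positive probability from every initial state. Indeed, by (A4), paths close to zero bring $n$ close to $e$ in $H^1$. Since $n$ stays bounded in $H^2$ by Proposition 2.1, they also bring it close to $e$ in $L^\infty$. Hence every invariant measure is carried by $S$.

On $S$ the function $1-n\cdot e$ is a nonnegative subsolution of $\partial_t+v\cdot\nabla-\gamma\Delta$ which vanishes on $\partial\mathcal O$. It therefore decays exponentially in $L^2$. Thus $n\equiv e$ under every invariant measure, and Theorem 4.1 applies. ∎

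### 4.1. The iterated brackets

For smooth fields $G$ supported in $K$ define

$$\mathcal L_gG=\operatorname{div}(g\otimes\Pi G+\Pi G\otimes g).$$

This field is again smooth and supported in $K$, and

$$
\langle\xi,\mathcal L_gG\rangle=-2\int_{\mathcal O}D(g,\Pi G)\,dx. \tag{4.1}
$$

**Lemma 4.3.** *If $W\in\Omega_0$ and (2.4) holds, then $\langle\xi(t),\mathcal L_g^{\,j}g\rangle=0$ for all $j\ge1$ and $0<t<1$.*

*Proof.* We first establish some regularity in time, on compact subintervals of $(0,1)$. The equations for $u$ and $\xi$ are

$$u'+\mu Au=-\mu\sigma W_1Ag-\Pi(v\cdot\nabla v),\qquad -\xi'+\mu A\xi=2\Pi(Dv).$$

Both $u$ and $\xi$ are bounded in $V$, so the right sides are bounded in $D(A^{-1/4})$. Hence $u$ and $\xi$ are Hölder continuous with values in $D(A^{5/8})\subset V\cap L^\infty$. The right sides are then $\beta$-Hölder with values in $H$, for some $\beta\in(0,\frac25]$.

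By Hölder maximal regularity for analytic semigroups [20], $u'$, $Au$, $\xi'$ and $A\xi$ are locally $\beta$-Hölder in $H$. By interpolation, $u$ and $\xi$ are Hölder continuous of order $\alpha\beta+1-\alpha$ in $D(A^\alpha)$, for $0\le\alpha\le1$. Using this twice with $\alpha=\frac58$, we reach $\beta=\frac25$. Taking now $\alpha=\frac45$, we conclude that $u$ and $\xi$ are $\frac{13}{25}$-Hölder in $D(A^{4/5})$.

Let $G$ be smooth and supported in $K$. The field $\Pi G$ need not vanish on the wall. It does belong to $D(A^{1/5})$, because $D(A^\alpha)=H\cap H^{2\alpha}$ for $\alpha<\frac14$ [13]. Therefore

$$\Theta_G(t,w)=\mu\langle A^{4/5}\xi,A^{1/5}\Pi G\rangle-2\int_{\mathcal O} D(u+\sigma w_1g,\Pi G)\,dx$$

is Hölder continuous in $t$ of order $\frac{13}{25}>\frac12$. Moreover,

$$\Theta_G(t,W(t))=\frac d{dt}\langle\xi,G\rangle,\qquad \partial_{w_1}\Theta_G=\sigma\langle\xi,\mathcal L_gG\rangle .$$

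Identity (2.4) states that $\Theta_g(t,W(t))=0$, so Lemma 2.2 gives the assertion for $j=1$. If the assertion holds for $j$, then $\Theta_G(t,W(t))=0$ for $G=\mathcal L_g^{\,j}g$. Lemma 2.2 then gives it for $j+1$. ∎

### 4.2. A property of a generic profile

**Lemma 4.4.** *For generic $g\in\mathcal G_K$ the following holds. If $\xi$ and $\nabla\xi$ are $g$-tame and $\langle\xi,\mathcal L_g^{\,j}g\rangle=0$ for all $j\ge1$, then $D=0$ on $\{g\neq0\}$.*

*Proof.* The orthogonality relations define a closed set of pairs $(g,\varphi)$, where $\varphi=(\xi,\nabla\xi)$. Fix a unit vector $\theta\in\mathbb R^2$ and $a_0\in C_c^\infty(\mathcal O)$, and put

$$\ell(g,\varphi)=\int_{\mathcal O}a_0^2\,e^{-2/(g\cdot\theta)^2}D(\theta^\perp,\theta^\perp)\,dx .$$

If these functionals vanish for countable dense sets of $\theta$ and $a_0$, then $D=0$ on $\{g\ne0\}$. So it suffices to check the hypothesis of Lemma 2.5.

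Given $g$ and $s$, define

$$a=a_0\,\frac{e^{-1/(g\cdot\theta)^2}}{(g\cdot\theta)^{s+1}},\qquad k=\frac1N\nabla^\perp\big(a\sin(N\theta\cdot x)\big),\qquad g_N=g+\delta k,\qquad\delta=N^{-s}.$$

The function $a$ is smooth and supported in $K$. Thus $g_N$ lies in $\mathcal G_K$, is bounded in $C^s$, and converges to $g$ in $C^{s-1}$. We have $\|k\|_{H^r}\lesssim N^r$ for all real $r$, and $\|k\|_{C^r}\lesssim N^r$ for $r\ge0$. The implicit constants in this proof do not depend on $N$.

Write $\mathcal L=\mathcal L_g$. If $\vartheta\in C_c^\infty(\mathcal O)$, then $\vartheta\Pi\vartheta$ is bounded on $H^r(\mathbb R^2)$ for $r\ge0$ by elliptic regularity, and for $r<0$ by duality. Hence $\|\mathcal LG\|_{H^r}\lesssim\|G\|_{H^{r+1}}$ for all real $r$ and all $G$ supported in $K$.

Let $\xi_N$ satisfy the orthogonality relations for $g_N$ and be bounded in $C^{s+3/2}_{\rm loc}$. Put $J=2s+3$ and expand

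$$
0=\big\langle\xi_N,(\mathcal L+\delta\mathcal L_k)^J(g+\delta k)\big\rangle=\sum_{j=0}^{J+1}\delta^j\langle\xi_N,T_j\rangle, \tag{4.2}
$$

where $T_j$ collects the terms in which $k$ occurs $j$ times. We shall see that only $T_2$ contributes at order $N^2$.

*The terms with $j=0$ and $j\ge3$.* The term with $j=0$ is $O(1)$. In Sobolev spaces of nonnegative order, each application of $\mathcal L$ or $\mathcal L_k$ costs at most a factor $N$. Hence $\|T_j\|\lesssim N^J$, and the terms with $j\ge3$ are $O(N^{3-s})$.

*The term with $j=1$.* The field $T_1$ is the sum of $\mathcal L^Jk$ and the fields $\mathcal L^b\mathcal L_k\mathcal L^cg$ with $b+c=J-1$. Since $\mathcal L^cg$ is a fixed smooth field,

$$
\|\mathcal L^b\mathcal L_k\mathcal L^cg\|_{H^r}\lesssim\|k\|_{H^{r+b+1}}\lesssim N^{r+b+1}\qquad\text{for all real }r. \tag{4.3}
$$

Thus $\|T_1\|_{H^r}\lesssim N^{r+J}$. The sequence $\xi_N$ is bounded in $H^{s+5/4}_{\rm loc}$, so

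$$\delta\,|\langle\xi_N,T_1\rangle|\lesssim N^{-s}N^{J-s-5/4}=N^{7/4}.$$

This is the step at which the extra regularity of $\xi$ is needed.

*The term with $j=2$.* Each summand of $T_2$ has the form $\mathcal L^i\mathcal L_kG$. Here either $G=\mathcal L^{J-1-i}k$, or $G=\mathcal L^b\mathcal L_k\mathcal L^cg$ with $b+c=J-2-i$. In both cases $\|G\|_{H^r}\lesssim N^{r+J-1-i}$. For $i\ge1$ this gives

$$\|\mathcal L^i\mathcal L_kG\|_{H^{-2}}\lesssim\|k\otimes\Pi G\|_{H^{i-1}}\lesssim N^{J-2}.$$

For $i=0$ and $c\ge1$, (4.1) and (4.3) show that the pairing with $\xi_N$ is also $O(N^{J-2})$. Since $\mathcal L_kg=\mathcal Lk$, the two remaining summands both equal $\mathcal L_k\mathcal L^{J-1}k$.

If $G\in\mathcal G_K$, then $\mathcal LG=[g,G]+2G\cdot\nabla g$, and the Lie bracket $[g,G]=g\cdot\nabla G-G\cdot\nabla g$ again belongs to $\mathcal G_K$. By induction, $\mathcal L^{J-1}k$ differs from the $(J-1)$-fold bracket of $g$ with $k$ by $O(N^{J-2})$ in $L^2$. The projection $\Pi$ fixes this bracket. Consequently, in $L^2$,

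$$\Pi\mathcal L^{J-1}k=(-1)^{s+1}N^{J-1}(g\cdot\theta)^{2s+2}\,a\,\theta^\perp\cos(N\theta\cdot x)+O(N^{J-2}).$$

Since $\delta^2N^{J-1}=N^2$, (4.1) and (4.2) now give

$$N^2\int_{\mathcal O}(g\cdot\theta)^{2s+2}a^2\cos^2(N\theta\cdot x)\,D_N(\theta^\perp,\theta^\perp)\,dx=O(N^{7/4}).$$

The symmetric gradients $D_N$ are bounded in $C^1(K)$, so we may replace $\cos^2$ by $\frac12$ in the limit. By the choice of $a$, this proves that $\ell(g_N,\varphi_N)\to0$. ∎

### 4.3. Density of the range

We use the unique continuation theorem of Fabre and Lebeau [8, 7] in the following form. Let $\phi\in L^2_{\rm loc}(H^1_{\rm loc})$ and $\pi\in L^2_{\rm loc}$ satisfy

$$\partial_t\phi-\mu\Delta\phi+a\cdot\nabla\phi+c\,\phi+\nabla\pi=0,\qquad\operatorname{div}\phi=0\qquad\text{in }(0,1)\times\mathcal O,$$

where $a$ is a continuous vector field and $c$ is a continuous matrix field. If $\phi$ vanishes on $(0,1)\times U$ for a nonempty open set $U$, then $\phi\equiv0$. No boundary condition is required.

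Let $g\neq0$ be as in Lemma 4.4, let $W\in\Omega_0$, and assume (2.4). By Lemmata 4.3 and 4.4, $D=0$ on $(0,1)\times U$, where $U$ is a disc contained in $\{g\ne0\}$. On $U$, therefore, $\xi$ coincides with a rigid field $\xi_0(t,x)=\alpha(t)+\beta(t)x^\perp$. Taking the curl of (2.3) on $U$ gives $\beta'=0$.

It follows that $\partial_t\xi_0$ is a gradient on the whole of $\mathcal O$. So $\phi=\xi-\xi_0$ satisfies the same equation as $\xi$, with a different pressure. This equation can be written as

$$\partial_t\phi+\mu\Delta\phi+v\cdot\nabla\phi-(\nabla v)^T\phi=\nabla\pi' .$$

We reverse time and apply the unique continuation theorem, which gives $\xi=\xi_0$ in $\mathcal O$. The no-slip condition then forces $\xi=0$. Hence $z_1=0$, and (A2) is proved.

## 5. Exponential mixing for an abstract random dynamical system

Let $\mathbf H$ be a separable Hilbert space, let $X\subset\mathbf H$ be a closed convex set containing $0$, and let $\Phi:X\times\Omega\to X$. Consider the chain $y_{k}=\Phi(y_{k-1},W^k)$, where the $W^k$ are independent with law $\mathbb P$. We denote its transition kernel by $P$.

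**Assumption 5.1.**

- **(A1)** $\Phi$ is bounded on bounded sets and has the properties in Proposition 2.1(2).
- **(A2)** For every $y\in X$ and almost every $W$, the set $D_W\Phi(y,W)\,\mathcal C$ is dense in $\mathbf H$.
- **(A3)** There are $\kappa,C>0$ and $\theta,q\in(0,1)$ such that, with $\mathcal V(y)=e^{\kappa|y|^2}$,
$$\mathbb E\big[|\Phi(y,W)-\Phi(y',W)|^{r}\,\mathcal V(\Phi(y,W))^2\big]\le C|y-y'|^{r}\,\mathcal V(y)^{2q}\qquad\text{for }r=0\text{ and }r=4\theta .$$
- **(A4)** The iterates of $\Phi(\cdot,0)$ converge to $0$, uniformly on bounded sets.

**Theorem 5.2.** *Under Assumption 5.1 the chain has a unique invariant measure $\mathfrak m$, and (3.1) holds at integer times. The image of $\mathfrak m$ under any bounded linear surjection $\mathbf H\to\mathbb R^d$ is absolutely continuous.*

### 5.1. A coupling lemma

**Lemma 5.3.** *Let $\mathcal K\subset X$ be compact and let $\alpha>0$. There are $r,C>0$ with the following property. For $y\in\mathcal K$ and $y'\in X$ with $|y-y'|\le r$, there are a map $T:\Omega\to\Omega$ and a set $G$ with $\mathbb P(G)\ge1-\alpha$ such that $\|T_*\mathbb P-\mathbb P\|_{TV}\le C|y-y'|$ and*

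$$|\Phi(y',TW)-\Phi(y,W)|\le\alpha|y-y'|+\mathbf 1_{\{W\notin G\}}|\Phi(y',W)-\Phi(y,W)| .$$

*Proof.* By compactness it suffices to consider $y,y'$ near a fixed point $\bar y$. Choose a compact set $G$ with $\mathbb P(G)\ge1-\alpha$ on which $D_W\Phi(\bar y,W)\,\mathcal C$ is dense. Since $D_y\Phi$ is compact, for each $W\in G$ there is a finite rank operator $M:\mathbf H\to\mathcal C$ such that

$$\|D_y\Phi(\bar y,W)+D_W\Phi(\bar y,W)M\|<\alpha/4 .$$

This inequality persists in a neighbourhood of $W$. Cover $G$ by finitely many such neighbourhoods, with operators $M_i$. Take Lipschitz functions $\chi_i\ge0$ supported in them, such that $\chi=\sum\chi_i\le1$ and $\chi=1$ on $G$. Put

$$TW=W+\sum_i\chi_i(W)\,M_i(y'-y).$$

The derivative of $\Phi$ is continuous and $G$ is compact. We may therefore take the supports of the $\chi_i$ so close to $G$, and $y,y'$ so close to $\bar y$, that on these supports the linearisation of $\Phi$ at $(\bar y,W)$ has an error of at most $\alpha|y-y'|/4$. Then $\Phi(y',TW)-\Phi(y,W)$ differs from $(1-\chi(W))\big(\Phi(y',W)-\Phi(y,W)\big)$ by at most $\alpha|y-y'|$.

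The shifts $TW-W$ lie in a fixed finite dimensional subspace of the Cameron–Martin space. Condition on the complementary Gaussian coordinates. Then $T$ acts on a finite dimensional Gaussian space, and $T-\mathrm{id}$ has supremum norm and Lipschitz constant $O(|y-y'|)$. The change of variables formula gives the bound in total variation. ∎

### 5.2. Proof of Theorem 5.2

Put $\Sigma(y,y')=\mathcal V(y)+\mathcal V(y')$ and

$$d(y,y')=\min\big\{1,\ \delta_0^{-1}|y-y'|^\theta\,\Sigma(y,y')\big\}.$$

*Step 1. For small $\delta_0$, whenever $d(y,y')<1$ there is a coupling with $\mathbb E\,d(y_2,y_2')\le\frac12d(y,y')$.*

If both chains use the same noise, then (A3) and Hölder's inequality give

$$\mathbb E\big[|y_2-y_2'|^\theta\,\Sigma(y_2,y_2')\big]\le C|y-y'|^\theta\,\Sigma(y,y')^q .$$

This proves the claim when $\Sigma(y,y')\ge R$, for some $R$ which does not depend on $\delta_0$.

Let $\Sigma(y,y')\le R$ and let $\alpha$ be small. Denote by $L_1,L_2$ the ratios $|y_k-y_k'|/|y-y'|$, $k=1,2$, for chains with the same noise. By (A3), $\mathbb EL_k^{4\theta}\le C_R$. By (A1), there is a compact set $\mathcal K$, depending only on $R$ and $\alpha$, which contains $y_1$ with probability at least $1-\alpha$.

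We use the same noise in the first step. If $y_1\in\mathcal K$ and $L_1\le\alpha^{-1/2}$, we apply Lemma 5.3 in the second step, which is possible when $\delta_0$ is small. We couple the noise of the second chain with $TW^2$ so that the two differ with probability at most $C_\alpha|y-y'|$. In all other cases we again use the same noise.

Outside the event on which this coupling fails, we have

$$|y_2-y_2'|\le(\alpha^{1/2}+\mathbf 1_BL_2)\,|y-y'|,$$

where $B$ is an event with $\mathbb P(B)\le2\alpha+C_R\alpha^{2\theta}$. For any coupling, $\mathbb E\,\Sigma(y_2,y_2')^2\le C_R$. Hölder's inequality gives

$$\mathbb E\,d(y_2,y_2')\le C_R\big(\alpha^{\theta/2}+\mathbb P(B)^{1/4}\big)\,\delta_0^{-1}|y-y'|^\theta+C_\alpha|y-y'| .$$

We also have $|y-y'|\le|y-y'|^\theta\le\delta_0\,d(y,y')$. The claim follows by choosing first $\alpha$ and then $\delta_0$.

*Step 2. Small sets.*

By (A3), there is $M$ such that $P^k\mathcal V\le\frac12\mathcal V+M$ for all $k\ge1$. We claim that there are an even integer $k$ and a number $p_0>0$ with the following property: whenever $\Sigma(y,y')\le8M$, the chains with the same noise satisfy $d(y_k,y_k')\le\frac12$ with probability at least $p_0$.

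Consider a sequence of initial points in $\{\mathcal V\le8M\}$ and a sequence of noises tending to zero. By (A1), the states after one step have a subsequence which converges to a point of a fixed bounded set. By (A4) and continuity, the states after $k$ steps eventually lie in a prescribed neighbourhood of $0$, for a suitable fixed $k$. Hence all sufficiently small noises bring the whole set $\{\mathcal V\le8M\}$ into this neighbourhood. Such noises have positive probability, which proves the claim.

*Step 3. Conclusion.*

We follow the proof of the weak Harris theorem in [16]. Let $\tilde d=(d\,(1+\beta\Sigma))^{1/2}$. For any coupling of $P^k(y,\cdot)$ and $P^k(y',\cdot)$,

$$\big(\mathbb E\,\tilde d(y_k,y_k')\big)^2\le\mathbb E\,d(y_k,y_k')\,\big(1+\tfrac12\beta\Sigma(y,y')+2\beta M\big).$$

By Step 1 and the bound $d\le1$, pairs of steps can always be coupled without increasing the mean of $d$. Hence there is a coupling for which the ratio of the right side to $\tilde d(y,y')^2$ is at most

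- $\frac12(1+2\beta M)$ if $d<1$;
- $(1+6\beta M)/(1+8\beta M)$ if $d=1$ and $\Sigma\ge8M$;
- $(1-p_0/2)(1+6\beta M)$ if $d=1$ and $\Sigma\le8M$.

For small $\beta$ all three numbers are less than $1$. So $P^k$ contracts the transport cost associated with $\tilde d$. Moreover,

$$\min\{1,|y-y'|\}\le\tilde d(y,y')\le C\,\Sigma(y,y').$$

It follows that the measures $P^{jk}(0,\cdot)$ form a Cauchy sequence in the dual Lipschitz metric. Their limit $\mathfrak m$ satisfies (3.1) at integer times, and it is therefore the unique invariant measure.

Finally, let $\Lambda:\mathbf H\to\mathbb R^d$ be a bounded linear surjection. By (A2), the $C^1$ map $W\mapsto\Lambda\Phi(y,W)$ is almost surely a submersion along one of countably many finite dimensional subspaces of $\mathcal C$. Conditioning on the complementary coordinates shows that its law is absolutely continuous. Since $\mathfrak m=\mathfrak mP$, so is $\Lambda_*\mathfrak m$. ∎

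## Appendix A. Proof of Proposition 2.1

By Ladyzhenskaya's inequality, the norm of $\mathcal Z$ controls $v$ and $\nabla n$ in $L^4_tL^4_x$. Hence $F$ defines a smooth map from $\mathcal Z\times\Omega$ to $L^2(V^*\times L^2)$. On a time interval $I$, its linearisation is $\operatorname{diag}(-\mu A,\gamma\Delta)$ plus an operator whose norm is at most a constant times

$$\epsilon(I)=\|v\|_{L^4(I;L^4)}+\|\nabla n\|_{L^4(I;L^4)}+|I|^{1/4}.$$

Maximal regularity, the contraction principle and the implicit function theorem give local existence, uniqueness and $C^1$ dependence on $(y_0,W)$.

The function $|m|^2=|n|^2$ satisfies

$$(\partial_t+v\cdot\nabla-\gamma\Delta)|n|^2\le-2\gamma\varepsilon^{-2}(|n|^2-1)|n|^2 .$$

Hence $|m|\le1$, and consequently $\nabla n\odot\nabla n=\nabla m\odot\nabla m+O(1+|\nabla m|)$.

We test (2.2) with $(u,-\lambda\Delta m)$. The cubic terms cancel, because $\langle u\cdot\nabla m,\Delta m\rangle=-\langle\nabla m\odot\nabla m,\nabla u\rangle$. What remains is

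$$\frac d{dt}\big(\|u\|^2+\lambda\|\nabla m\|^2\big)+\mu\|\nabla u\|^2+\lambda\gamma\|\Delta m\|^2\le C\big(1+\|u\|^2+\|\nabla m\|^2\big).$$

This gives existence on $[0,1]$ and the bound in $\mathcal Z$.

The lower order terms in the equation for $m$ vanish on $\partial\mathcal O$. The norm of all lower order terms of (2.2) in $L^2(I;H\times H_0^1)$ is at most $C\epsilon(I)(1+\|(u,m-e)\|_{\mathcal Z_1(I)})$. We start from a time in $(0,t_0)$ at which the $V\times H^2$ norm is controlled. We then divide the remaining interval into a controlled number of intervals with small $\epsilon(I)$. This gives the bound in $\mathcal Z_1$.

The adjoint solution is defined by duality, and it is bounded in $L^2(V\times L^2)$. The lower order terms in (2.3) have norm at most $C\epsilon(I)\|z\|_{\mathcal Z_*(I)}$ in $L^2(I;H\times H^{-1})$. The same argument, run backwards in time, proves (3).

By the Aubin–Lions lemma, a bounded sequence in $\mathcal Z$ has a subsequence which converges in $\mathbf H$ at almost every time. Continuous dependence from such a time onwards gives convergence at $t=1$. Applying this to (2.2) and to its linearisation, we obtain both compactness assertions in (2). ∎

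## Appendix B. Proof of Proposition 2.3

All estimates below are local in space and time, on domains which shrink at each of finitely many steps. We write $\mathscr C^r$ for the Hölder–Zygmund spaces, and $r-$ for any number smaller than $r$.

We use the bound $\|e^{\tau\Delta}G\|_{\mathscr C^{r+a}}\lesssim\tau^{-a/2}\|G\|_{\mathscr C^r}$. Let $\phi$ be a solution of $\partial_t\phi-c\Delta\phi=G$ which is bounded in some negative Sobolev space. Then

$$
\|G(t')\|_{\mathscr C^r}\lesssim|t-t'|^\alpha\ \text{ for }t'\le t\qquad\Longrightarrow\qquad\phi(t)\text{ is bounded in }\mathscr C^{(r+2+2\alpha)-}. \tag{B.1}
$$

To localise this statement, subtract from $\phi$ the heat potential of a cut-off of $G$. The difference is caloric in the interior. The analogue of (B.1) holds in the $L^p$-Sobolev scale and for backward equations. For the two Stokes systems we apply it to the vorticity, and then use elliptic regularity at time $t$.

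By Proposition 2.1, $v$ and $\nabla n$ are bounded in every $L^p$ with $p<\infty$, and $\nabla\xi$ and $\eta$ are bounded in $L^2$, uniformly in time. We use the Sobolev version of (B.1) with $\alpha=0$. One application shows that $v$ and $\nabla n$ are Hölder continuous in space. Two applications to (2.3) show that $\nabla\xi$ and $\eta$ are first in every $L^p$, and then Hölder continuous in space.

Assume now that $v,\nabla n,\nabla\xi,\eta$ are bounded in $\mathscr C^r$, where $0<r\le s-\frac14$. Fix $t$, and make the transformation (2.1) with the path $W-W(t)$ in place of $W$. At time $t$ the transformed unknowns coincide with $v,n,\eta$. At a time $t'$, the right sides of their heat or Stokes equations consist of two groups of terms.

The first group consists of $\mu\sigma(W_1(t')-W_1(t))\Delta g$ and the commutators of $\Delta$ with the rotation $R_{\sigma(W_2(t')-W_2(t))}$. These terms are $O(|t-t'|^{2/5})$ in the following spaces:

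- $\mathscr C^{s-2}$ for the velocity;
- $\mathscr C^{\min(r,s-2)}$ for the director;
- $\mathscr C^{\min(r-1,s-2)}$ for $\eta$.

The second group consists of the remaining terms. They are bounded in $\mathscr C^r$ in the equations for $n$ and $\xi$, and in $\mathscr C^{r-1}$ in the equations for $v$ and $\eta$.

By (B.1), with $\alpha=\frac25$ for the first group and $\alpha=0$ for the second,

$$n(t)\in\mathscr C^{\min(r+2,\,s+4/5)-},\qquad v(t),\eta(t)\in\mathscr C^{\min(r+1,\,s+4/5)-},\qquad \xi(t)\in\mathscr C^{(r+2)-},$$

with uniform bounds. After finitely many steps we reach $r=s-\frac14$. One more step bounds $v,n,\eta,\nabla\xi$ in $\mathscr C^{(s+3/4)-}\subset C^{s+1/2}$. ∎

## Appendix C. Basic estimates for the solution

### C.1. Verification of (A3)

Put $\mathcal D=\|\nabla v\|^2+\|\Delta n\|^2$, so that $|y|^2\le C\mathcal D$. We apply Itô's formula to $|y|^2$. We use the cancellation of the cubic terms, the bound $|n|\le1$, and the identity $\langle\nabla n,\nabla(n\times h)\rangle=\langle\nabla n,n\times\nabla h\rangle$. The result is

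$$d|y|^2\le(C-c\mathcal D)\,dt+dM,\qquad d\langle M\rangle\le C|y|^2dt,$$

where $M$ is a local martingale. Multiply by $q^{1-t}$, with $q<1$ close to $1$, and use the exponential supermartingale. For small $\kappa$, some $c'>0$ and $0\le t\le1$, this gives

$$
\mathbb E\exp\Big(4\kappa q^{1-t}|y(t)|^2+4\kappa c'\int_0^t\mathcal D\,d\tau\Big)\le Ce^{4\kappa q|y_0|^2}. \tag{C.1}
$$

In particular, by Jensen's inequality,

$$
\sup_{0\le t\le1}\mathbb E\,\mathcal V(y(t))\le C\,\mathcal V(y_0). \tag{C.2}
$$

Let $y'$ be a second solution with the same noise, and put $\bar v=v'-v$ and $\bar n=n'-n$. Modulo gradients, the elastic force is $-\lambda(\nabla n)^T\Delta n$. In Itô's formula for $|y'-y|^2$, the two terms containing $\langle\bar v\cdot\nabla n',\Delta\bar n\rangle$ cancel. The remaining trilinear terms are bounded by

$$C\|\nabla v\|\big(\|\bar v\|_{L^4}^2+\|\nabla\bar n\|_{L^4}^2\big)+C\|\Delta n\|\,\|\bar v\|_{L^4}\|\nabla\bar n\|_{L^4}.$$

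The function $f$ is Lipschitz on the unit ball, and the Itô corrections are at most $C\|\nabla\bar n\|^2$. By the inequalities of Ladyzhenskaya and Young, the process

$$|y'(t)-y(t)|^2\exp\Big(-C_0\int_0^t(1+\mathcal D)\,d\tau\Big)$$

is a supermartingale for some $C_0$. Choose $\theta$ with $4\theta\le1$ and $\theta C_0\le\kappa c'$. The Cauchy–Schwarz inequality, Jensen's inequality and (C.1) give (A3).

### C.2. Verification of (A4)

For (1.3), the solution with $W=0$ decays exponentially in $H$.

For (1.1) with $W=0$, consider the energy

$$E(y)=|y|^2+\frac{\lambda}{2\varepsilon^2}\int_{\mathcal O}(1-|n|^2)^2\,dx .$$

It satisfies

$$\frac{dE}{dt}=-2\mu\|\nabla v\|^2-2\lambda\gamma\|\Delta n-f(n)\|^2 .$$

Orbits are relatively compact by Proposition 2.1. By LaSalle's principle, every limit point satisfies $v=0$ and $\Delta n=f(n)$. By Assumption 3.1 it is the point $y=0$.

Thus $E$ decreases to $0$ along every orbit. If $B\subset X$ is bounded, Dini's theorem makes this convergence uniform on the compact closure of $\Phi(B,0)$. This proves (A4).

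## References

1. A. Agrachev and A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).
2. Z. Brzeźniak, E. Hausenblas and P. Razafimandimby, *Some results on the penalised nematic liquid crystals driven by multiplicative noise*, arXiv preprint (2013).
3. C. De Lellis and L. Székelyhidi, *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
4. H. Du and Changyou Wang, *Global weak solutions to the stochastic Ericksen–Leslie equations in dimension two*, arXiv:2011.09355.
5. H. Du and Chuntian Wang, *Partial regularity for the three-dimensional stochastic Ericksen–Leslie equations*, arXiv:2401.03662.
6. W. E, J. Mattingly and Ya. Sinai, *Gibbsian dynamics and ergodicity for the stochastically forced Navier–Stokes equation*, Comm. Math. Phys. 224 (2001).
7. C. Fabre, *Uniqueness results for Stokes equations and their consequences in linear and nonlinear control problems*, ESAIM Control Optim. Calc. Var. 1 (1996).
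8. C. Fabre and G. Lebeau, *Prolongement unique des solutions de l'équation de Stokes*, Comm. Partial Differential Equations 21 (1996).
9. Z. Feng, J. Grotowski, M.-C. Hong, C. van der Heide and J. Wu, *Existence of strong solutions of the stochastic Ericksen–Leslie system with general Frank constants*, arXiv:2612.04344.
10. F. Flandoli and B. Maslowski, *Ergodicity of the 2-D Navier–Stokes equation under random perturbations*, Comm. Math. Phys. 172 (1995).
11. J. Földes, N. Glatt-Holtz, G. Richards and E. Thomann, *Ergodic and mixing properties of the Boussinesq equations with a degenerate random forcing*, J. Funct. Anal. 269 (2015).
12. P. Friz and A. Shekhar, *Doob–Meyer for rough paths*, Bull. Inst. Math. Acad. Sin. (N.S.) 8 (2013).
13. H. Fujita and H. Morimoto, *On fractional powers of the Stokes operator*, Proc. Japan Acad. 46 (1970).
14. A. Gerasimovičs and M. Hairer, *Hörmander's theorem for semilinear SPDEs*, Electron. J. Probab. 24 (2019).
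15. M. Hairer and J. Mattingly, *Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing*, Ann. of Math. 164 (2006); and *Spectral gaps in Wasserstein distances and the 2D stochastic Navier–Stokes equations*, Ann. Probab. 36 (2008).
16. M. Hairer, J. Mattingly and M. Scheutzow, *Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations*, Probab. Theory Related Fields 149 (2011).
17. S. Kuksin, V. Nersesyan and A. Shirikyan, *Exponential mixing for a class of dissipative PDEs with bounded degenerate noise*, Geom. Funct. Anal. 30 (2020).
18. S. Kuksin and A. Shirikyan, *Mathematics of Two-Dimensional Turbulence*, Cambridge University Press, 2012.
19. F.-H. Lin and C. Liu, *Nonparabolic dissipative systems modeling the flow of liquid crystals*, Comm. Pure Appl. Math. 48 (1995).
20. A. Lunardi, *Analytic Semigroups and Optimal Regularity in Parabolic Problems*, Birkhäuser, 1995.
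21. J. Mattingly and É. Pardoux, *Malliavin calculus for the stochastic 2D Navier–Stokes equation*, Comm. Pure Appl. Math. 59 (2006).
22. J.-C. Saut and B. Scheurer, *Unique continuation for some evolution equations*, J. Differential Equations 66 (1987).
23. A. Shirikyan, *Control and mixing for 2D Navier–Stokes equations with space-time localised noise*, Ann. Sci. Éc. Norm. Supér. 48 (2015).
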